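\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mc}{\overline{M}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\irr}{\mathrm{irr}}

\title{{\bf Sewing, differential inequalities and\\ modular invariance in higher genus}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to the exponent of a logarithm, how strongly modular
invariance constrains chiral partition functions of large genus. The genus-$g$
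partition function of a holomorphic vertex operator algebra of central charge
$c$ is a section of the $c/2$-th power of the Hodge line bundle on the moduli
space of stable curves. In genus one, a nonzero section vanishes at the cusp to
order at most $c/24$. In genus $g$ the corresponding bound is $c/2s_{g}$, where
$s_{g}$ is the slope of the moduli space in the sense of Harris and Morrison.
We prove that for large $g$,
$$\frac{12\pi^{2}+o(1)}{(\log g)^{2}}\le s_{g}\le \frac{66}{\log g}.$$
The previous bounds were of order $1/g$ from below and $6+O(1/g)$ from above.
In particular, $s_{g}$ tends to $0$, so no bound on the order of vanishing is
uniform in the genus. The inequality $s_{g}>6$, which has been proposed as a
route to the uniqueness of the moonshine module, fails for all large $g$.
The lower bound is proved by sewing an annulus. The upper bound is proved by
solving a system of differential inequalities linking genus $g$ to genus $g-1$.
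\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

This paper belongs to the study of conformal field theories in the sense of
Segal \cite{S} constructed from vertex operator algebras. In genus one, the
modular invariance of these theories was proved by Zhu \cite{Z} for vertex
operators and by Huang \cite{H1}, \cite{H2} for intertwining operators. The
correlation functions of \cite{H1} are sections of bundles over moduli spaces
of tori, and their $q$-expansions are given by sewing. The same picture is now
available in every genus (see \cite{DGT}, \cite{G} and \cite{GZ}). We take up
the next question: how much of a higher-genus partition function is forced by
modular invariance?

In genus one the answer is the valence formula. The character of a holomorphic
vertex operator algebra $V$ of central charge $c$, multiplied by $\eta(\tau)^{c}$,
is a modular form of weight $c/2$. It is therefore determined by the
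dimensions of the weight spaces $V_{(n)}$ with $n\le c/24$. This fact fixes the
character of the moonshine module $V^{\natural}$ \cite{FLM} and underlies the
notion of extremal vertex operator algebra \cite{Ho}.

In genus $g$, the partition function $Z_{g}(V)$ is a section of the $c/2$-th
power of the Hodge line bundle $\lambda$ on the moduli space $\Mb_{g}$ of stable
curves; see Codogni \cite{Co} and Carpi--Codogni \cite{CC}. The role of the
number $12$ in the valence formula is taken by the {\it slope} $s_{g}$. This is
the infimum of the ratio of weight to order of vanishing along the boundary,
taken over all nonzero sections of powers of $\lambda$.

The slope bears on the uniqueness of $V^{\natural}$, one of the open problems
in \cite{H3}. Suppose that $V$ is holomorphic with $c=24$ and $V_{(1)}=0$. At the
first genus where $Z_{g}(V)$ and $Z_{g}(V^{\natural})$ differ, their difference
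has weight $12$ and vanishes to order at least $2$ along the boundary. So the
inequality $s_{g}>6$ for all $g$ would force the two algebras to have the same
partition functions. This connection is developed in \cite{Co} and \cite{CC}.

Harris and Morrison \cite{HM} conjectured that $s_{g}\ge 6+12/(g+1)$.
Counterexamples were found by Farkas--Popa \cite{FP} and Farkas \cite{F}, but to
our knowledge every effective divisor constructed so far has slope greater than
$6$. The known general lower bounds, due to Harris--Morrison \cite{HM}, Chen
\cite{Ch} and Pandharipande \cite{P}, are of order $1/g$. Whether $s_{g}$ stays
bounded away from $0$ is a central question of the survey \cite{CFM}.

These works construct explicit divisors, or explicit curves covering
$\Mb_{g}$. We construct neither. Our main result (Theorem \ref{main}) is that
for all sufficiently large $g$,
$$\frac{12\pi^{2}+o(1)}{(\log g)^{2}}\le s_{g}\le \frac{66}{\log g}.$$
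Thus $s_{g}\to 0$, but more slowly than every negative power of $g$. In the language of
conformal field theory (Corollary \ref{cft}), a genus-$g$ partition function is
determined by the terms of weight at most $c(\log g)^{2}/200$ in its sewing
expansion. On the other hand, for infinitely many $c$, modular invariance and
the terms of weight less than $c\log g/140$ do not determine it.

For the lower bound we go to a point where the norm of a section is largest,
and vary the sewing parameter of a wide annulus in that surface. The use of such
a point is classical for Siegel modular forms (see \cite{PY}), and the use of a
collar of a short geodesic follows Buser--Sarnak \cite{BS}. The additional
ingredient is a bound, independent of the genus, for the curvature of $\lambda$
under sewing.

For the upper bound we count sections, as Tai \cite{T} did for abelian
varieties. A direct count fails here, because the bound it gives for the number
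of conditions soon exceeds the number of sections. We show instead that the number of conditions needed to
raise the order of vanishing in genus $g$ is controlled by the number of
sections {\it which already vanish} to almost that order in genus $g-1$. This
gives a differential inequality. By Mirzakhani's estimates of Weil--Petersson
volumes \cite{Mi}, its coefficient is bounded independently of $g$.

We do not determine the exact power of $\log g$. Nor do we produce sections of
a prescribed weight such as $12$. So the uniqueness of $V^{\natural}$ is not
decided here; what we show is that it cannot be obtained from the inequality $s_{g}>6$.

The reader is assumed to know the basic facts on $\Mb_{g,n}$ in \cite{ACG} and on
volumes of divisors in \cite{L}. The other results we need are stated where
they are used. Vertex operator algebras do not enter the proofs.

Section 1 introduces modular forms of genus $g$ and compares their orders
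along the different boundary divisors. In Section 2 we estimate the Hodge metric
under sewing, and in Section 3 we deduce the lower bound. Section 4 contains an
inequality for volumes on a fibration. From it we derive the differential
inequalities in Section 5. They are solved, and the main theorem is proved, in
Section 6.

\paragraph{Notations and conventions}
All varieties are over $\mathbb{C}$. We write $\Mb_{g,n}$ for the moduli stack and
$\Mc_{g,n}$ for its coarse space. The boundary classes on $\Mb_{g}$ are
$\delta_{0},\dots,\delta_{[g/2]}$, where $\delta_{0}$ corresponds to nonseparating
nodes, and $\delta$ is their sum. On $\Mb_{g,n}$ the nonseparating boundary class
is $\delta_{\irr}$, the cotangent classes are $\psi_{j}$, and the kappa classes are
those of \cite{ACG}. We write $\kappa$ for $\kappa_{1}$. On $\Mb_{g}$ the class
$\kappa=12\lambda-\delta$ is ample. For $\mathbb{Q}$-divisor classes, $D\le D'$ means
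that a positive multiple of $D'-D$ is effective.

\section{Modular forms of genus $g$}

In this section we define the slope and show that it is controlled by the
single divisor $\delta_{0}$. We assume $g\ge 3$.

A {\it modular form of genus $g$ and weight $k\in\mathbb{Z}_{+}$} is a section $F$
of $\lambda^{\otimes k}$ on $\Mb_{g}$. For $F\ne 0$, let $\ord_{i}F$ be its order of
vanishing along $\delta_{i}$, and let $\ord F=\min_{i}\ord_{i}F$. The {\it slope} is
$$s_{g}=\inf\Bigl\{\frac{k}{\ord F}\;\Big|\;F\ne 0 \mbox{ of weight }k,\ \ord F>0\Bigr\}.$$
After its boundary components are removed, the zero divisor of $F$ has class
$k\lambda-\sum_{i}(\ord_{i}F)\delta_{i}$. So $s_{g}$ is the slope of \cite{HM}.

\begin{lemma}\label{pseff}
If $s\lambda-\delta$ is pseudo-effective, then $s_{g}\le s$.
\end{lemma}
\pf
The class $12\lambda=\kappa+\delta$ is big. Hence $s'\lambda-\delta$ is big for every
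rational $s'>s$, and a positive multiple of it has a nonzero section.
\epfv

We use two known results. By Moriwaki \cite{Mo}, the class
\begin{equation}\label{moriwaki}
\mathsf{M}=\lambda-\frac{g}{8g+4}\delta_{0}-\sum_{i=1}^{[g/2]}\frac{4i(g-i)}{8g+4}\delta_{i}
\end{equation}
is pseudo-effective. Next, for $i\ge 1$ let
$I_{i}=\int_{\Mb_{i,1}}\psi^{3i-2}=1/(24^{i}i!)$. Then
\begin{equation}\label{integrals}
\int_{\Mb_{i,1}}\delta_{\irr}\,\psi^{3i-3}=12i\,I_{i},\qquad
\int_{\Mb_{i,1}}\lambda\,\psi^{3i-3}=\frac{i(i+4)}{5}\,I_{i}.
\end{equation}
The first formula follows from the string equation. The second is equivalent to
the evaluation $60/(i+4)$ of the ratio of the two integrals in \cite{P}.

\begin{prop}\label{compare}
Let $F\ne 0$ have weight $k$, and suppose that $\beta=(\ord_{0}F)/k\ge 1$. Then
$s_{g}\le 11/(10\beta)$.
\end{prop}
\pf
Put $b_{i}=(\ord_{i}F)/k\ge 0$. The class $D=\lambda-\sum_{i}b_{i}\delta_{i}$ is
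represented by an effective $\mathbb{Q}$-divisor containing no boundary component.

Fix $1\le i\le [g/2]$ and map $\Mb_{i,1}$ to $\Mb_{g}$ by attaching a general
pointed curve of genus $g-i$. The pullback of $D$ is effective. The classes
$\lambda$ and $\delta_{0}$ pull back to $\lambda$ and $\delta_{\irr}$, the class
$\delta_{i}$ pulls back to $-\psi$ plus an effective class, and the other
$\delta_{j}$ pull back to effective classes. Thus
$\lambda+b_{i}\psi-\beta\delta_{\irr}\ge 0$ on $\Mb_{i,1}$. Since $\psi$ is nef, we may
intersect with $\psi^{3i-3}$, and (\ref{integrals}) gives
$$b_{i}\ge i\Bigl(12\beta-\frac{i+4}{5}\Bigr).$$

If $i\le 50\beta$, then $(i+4)/5\le 11\beta$, so $b_{i}\ge\beta$. If $i>50\beta$, then
the coefficient of $-\delta_{i}$ in (\ref{moriwaki}) is at least $i/5>10\beta$.
Hence the pseudo-effective class $D+\frac{1}{10}\mathsf{M}$ has the form
$\frac{11}{10}\lambda-\sum_{i}b_{i}'\delta_{i}$ with every $b_{i}'\ge\beta$. Now apply
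Lemma \ref{pseff}.
\epfv

\section{Sewing and the Hodge metric}

In this section we bound the curvature of $\lambda$ along a family obtained by
sewing.

Let $\Sigma$ be a compact Riemann surface of genus $g\ge 2$. By an {\it annulus of
modulus $m$} in $\Sigma$ we mean a noncontractible conformal embedding of
$\{e^{-2\pi m}\le|z|\le 1\}$. Put $q_{0}=e^{-2\pi m}$ and $w=q_{0}/z$. Cut $\Sigma$ along a
circle in the annulus and complete the two sides by the discs $|z|\le 1$ and
$|w|\le 1$. Sewing these discs by the relation $zw=q$ gives a holomorphic family
of stable curves $\Sigma_{q}$ for $|q|<1$.

We have $\Sigma_{q_{0}}=\Sigma$, the curve $\Sigma_{0}$ has one node, and a local equation of
the boundary pulls back to $q$. For $q\neq 0$, the smooth curve $\Sigma_{q}$ contains
$A_{q}=\{|q|<|z|<1\}$. We write $q=e^{-\zeta}$ and $s=\mathrm{Re}\,\zeta$.

Locally in $q\ne 0$, choose a symplectic homology basis. Let
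$\omega_{1},\dots,\omega_{g}$ be the normalized holomorphic differentials, $\Omega$ the
period matrix, and $Y=\mathrm{Im}\,\Omega$. Then
$\frac{i}{2}\int\omega_{j}\wedge\overline{\omega}_{l}=Y_{jl}$. If $\omega_{j}=f_{j}(z)\,dz/z$ on
$A_{q}$, Rauch's variational formula \cite{R} reads
\begin{equation}\label{rauch}
q\frac{d\Omega_{jl}}{dq}=\oint f_{j}(z)f_{l}(z)\frac{dz}{z},
\end{equation}
with the integral taken around $A_{q}$. (The normalization can be checked on
$\mathbb{C}^{\times}/q^{\mathbb{Z}}$, where $f=1/2\pi i$ and $\Omega=(\log q)/2\pi i$.)

Define
$$\varphi(s)=-\log s-2\sum_{n\ge 1}\log(1-e^{-2ns}),\qquad s>0.$$

\begin{prop}\label{curvature}
The function $\log\det Y+\varphi(s)$ is subharmonic in $q$.
\end{prop}
\pf
Write $\|\cdot\|$ for the Hilbert--Schmidt norm and $\Omega'=d\Omega/d\zeta$. Since
$\Omega$ is holomorphic and symmetric,
\begin{equation}\label{ddbar}
4\,\partial_{\zeta}\partial_{\bar\zeta}\log\det Y=-\|Y^{-1/2}\Omega'Y^{-1/2}\|^{2}.
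\end{equation}

The differentials $\eta_{j}=\sum_{l}(Y^{-1/2})_{jl}\omega_{l}$ are orthonormal on
$\Sigma_{q}$. On $A_{q}$, expand $\eta_{j}=\sum_{n\in\mathbb{Z}}c_{jn}z^{n}dz/z$. The forms
$z^{n}dz/z$ are orthogonal on $A_{q}$, with squared norms
$$N_{0}=2\pi s,\qquad N_{n}=\frac{\pi(1-e^{-2ns})}{n}\quad(n\ne 0).$$
Restriction from $\Sigma_{q}$ to $A_{q}$ does not increase norms. So the
$g\times\mathbb{Z}$ matrix $U=(c_{jn}N_{n}^{1/2})$ has operator norm at most $1$.

By (\ref{rauch}), the $(j,l)$ entry of $Y^{-1/2}\Omega'Y^{-1/2}$ is
$-2\pi i\sum_{n}c_{jn}c_{l,-n}$. This matrix is therefore $-2\pi i\,UDU^{t}$, where
the only nonzero entries of $D$ are $D_{n,-n}=(N_{n}N_{-n})^{-1/2}$. For $n\ne 0$ we
have $N_{n}N_{-n}=4\pi^{2}\sinh^{2}(ns)/n^{2}$. Thus
$$\|Y^{-1/2}\Omega'Y^{-1/2}\|^{2}\le 4\pi^{2}\|D\|^{2}
=\frac{1}{s^{2}}+2\sum_{n\ge 1}\frac{n^{2}}{\sinh^{2}(ns)}=\varphi''(s).$$
Since $4\,\partial_{\zeta}\partial_{\bar\zeta}\varphi(s)=\varphi''(s)$, the result follows from
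(\ref{ddbar}).
\epfv

\begin{lemma}\label{eisenstein}
For $s>0$, we have $-\varphi'(s)<\frac{1}{6}\left(1+\pi^{2}/s^{2}\right)$.
\end{lemma}
\pf
Let $E_{2}(\tau)=1-24\sum_{n\ge 1}n/(e^{-2\pi in\tau}-1)$. Then
$$-\varphi'(s)=\frac{1}{s}+4\sum_{n\ge 1}\frac{n}{e^{2ns}-1}
=\frac{1}{s}+\frac{1-E_{2}(is/\pi)}{6}.$$
The transformation law of $E_{2}$ gives
$E_{2}(is/\pi)=6/s-(\pi^{2}/s^{2})E_{2}(i\pi/s)$. Hence
$-\varphi'(s)=\frac{1}{6}\bigl(1+(\pi^{2}/s^{2})E_{2}(i\pi/s)\bigr)$, and $E_{2}<1$ on the
imaginary axis.
\epfv

\section{A valence inequality in genus $g$}

In this section we prove the lower bound for $s_{g}$.

Write a modular form of weight $k$ locally as
$F=f\cdot(\omega_{1}\wedge\cdots\wedge\omega_{g})^{\otimes k}$. Its Hodge norm is the function
$\|F\|^{2}=|f|^{2}(\det Y)^{k}$ on the moduli space of smooth curves. Near a stable
curve whose nodes have sewing parameters $q_{1},\dots,q_{p}$, the norm of a local
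generator of $\lambda$ grows at most like a power of $-\log|q_{1}\cdots q_{p}|$ (see
\cite{Fay}). Consequently,
\begin{equation}\label{decay}
\|F\|=O(|q_{1}\cdots q_{p}|^{b})\qquad\mbox{for every }b<\ord F.
\end{equation}

\begin{thm}\label{valence}
Let $F\ne 0$ be a modular form of genus $g$ and weight $k$ with $\ord F>0$. Then
there is a smooth curve $\Sigma$ of genus $g$ such that, whenever $\Sigma$ contains an
annulus of modulus $m$,
$$\ord F\le\frac{k}{12}\Bigl(1+\frac{1}{4m^{2}}\Bigr).$$
\end{thm}
\pf
By (\ref{decay}), $\|F\|$ tends to $0$ at the boundary. So $\log\|F\|^{2}$ attains its
maximum $\mu$ at a smooth curve $\Sigma$. Form the family $\Sigma_{q}$ from an annulus of
modulus $m$ in $\Sigma$, and put $s_{0}=2\pi m$. For $0<b<\ord F$, let
$$u(q)=\log\|F(\Sigma_{q})\|^{2}+k\varphi(s)+2bs,\qquad s=-\log|q|.$$

By Proposition \ref{curvature}, $u$ is subharmonic on $0<|q|<1$. By
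(\ref{decay}), it is bounded above near $q=0$, so it extends subharmonically to
the disc. For $0<s<s_{0}$, the maximum principle gives
$$\mu+k\varphi(s_{0})+2bs_{0}=u(q_{0})\le\max_{|q|=e^{-s}}u(q)\le\mu+k\varphi(s)+2bs.$$
Letting $s$ increase to $s_{0}$, we obtain $2b\le-k\varphi'(s_{0})$. Now apply Lemma
\ref{eisenstein} and let $b$ increase to $\ord F$.
\epfv

The next lemma is standard (compare \cite{BS}). Put
$$r_{g}=\log(4g-2),\qquad m_{g}=\frac{\arctan\sinh(r_{g}/2)}{r_{g}}.$$

\begin{lemma}\label{collar}
Every compact Riemann surface of genus $g\ge 2$ contains annuli of every modulus
less than $m_{g}$.
\end{lemma}
\pf
Let $\gamma$ be a shortest closed hyperbolic geodesic, of length $\ell$. It is
simple. An open disc of radius $\ell/2$ is embedded, so comparing areas gives
$\cosh(\ell/2)\le 2g-1$. Hence $\ell\le 2r_{g}$.

Two distinct lifts of $\gamma$ to the hyperbolic plane are at distance at least
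$\ell/2$. Otherwise the image of their common perpendicular, closed up by an arc of
$\gamma$ of length at most $\ell/2$, would be a noncontractible loop shorter than
$\gamma$. So the open $\ell/4$-neighborhood of $\gamma$ is an embedded cylinder. Its
modulus is
$$\frac{2}{\ell}\int_{0}^{\ell/4}\frac{d\rho}{\cosh\rho}=\frac{2}{\ell}\arctan\sinh(\ell/4).$$
This decreases with $\ell$, and equals $m_{g}$ when $\ell=2r_{g}$.
\epfv

Since $m_{g}\sim\pi/(2\log g)$, Theorem \ref{valence} and Lemma \ref{collar} give:

\begin{cor}\label{lower}
For $g\ge 3$,
$$s_{g}\ge\frac{12}{1+1/(4m_{g}^{2})}=\frac{12\pi^{2}+o(1)}{(\log g)^{2}}.$$
\end{cor}

\begin{rema}
{\rm The proof of Theorem \ref{valence} uses only three facts: $\|F\|$ is a function
on the moduli space, $\log|f|^{2}$ is plurisubharmonic, and (\ref{decay}) holds. It
therefore applies without change to vector-valued forms of real weight $k>0$ with
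a unitary multiplier system. These are the forms associated with a weakly conformal
field theory whose modular functor is unitary.}
\end{rema}

\section{Volumes of divisors on fibrations}

In this section we bound the volume of a divisor on the total space of a
fibration by a volume on the base. The important point is that the class on the
base need not be nef.

For a Cartier divisor $D$ on an $n$-dimensional projective variety, the volume is
$\vol(D)=\limsup_{m}n!\,h^{0}(mD)/m^{n}$. It is a birational invariant. It extends to a
continuous function of real numerical classes, homogeneous of degree $n$. It does
not decrease when an effective class is added, and it is positive exactly on big
classes \cite{L}. We need two deeper results.

\begin{thm}\label{quoted}
Let $X$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
\item {\rm (Fujita approximation; \cite[Theorem 4.1]{BDPP}, \cite[Section 11.4]{L}.)}
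Let $M$ be a big $\mathbb{Q}$-divisor. There is a sequence of birational morphisms
$\mu:X'\to X$, with $X'$ smooth and projective, and of ample $\mathbb{Q}$-divisors $B$ on
$X'$, such that $B^{n}$ and $\mu^{*}M\cdot B^{n-1}$ both tend to $\vol(M)$.

\item {\rm (\cite[Corollary C]{BFJ}.)} The volume is continuously differentiable on the
big cone. If $D$ is a big $\mathbb{Q}$-divisor and $S$ is a prime divisor, then
$$\frac{d}{dt}\Big|_{t=0}\vol(D+tS)=n\vol_{X|S}(D).$$
Here $\vol_{X|S}(D)$ is the limit superior, over sufficiently divisible $m$, of
$(n-1)!/m^{n-1}$ times the rank of $H^{0}(X,mD)\to H^{0}(S,mD|_{S})$.
\end{enumerate}
\end{thm}

Let $\pi:Z\to X$ be a surjective morphism of normal projective varieties of
dimensions $n+k$ and $n\ge 1$. Let $N$ be a nef $\mathbb{Q}$-Cartier divisor on $Z$. Assume
that over a dense open set $U\subset X$ the fibers are integral of dimension $k$,
and that $N^{k}$ has degree $d>0$ on them. For an irreducible curve $\Gamma\subset X$ meeting
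$U$, let $Z_{\Gamma}$ be the closure of $\pi^{-1}(\Gamma\cap U)$.

\begin{prop}\label{fibration}
Let $H$ be a $\mathbb{Q}$-Cartier divisor on $X$ such that
$N^{k+1}\cdot Z_{\Gamma}\le d\,(H\cdot\Gamma)$ for every such curve $\Gamma$. Then for every
$\mathbb{Q}$-Cartier divisor $L$ on $X$,
$$\vol(\pi^{*}L+N)\le\binom{n+k}{k}\,d\,\vol(L+H).$$
\end{prop}
\pf
Put $A=\pi^{*}L+N$ and $M=L+H$. Let $X'\to X$ be birational with $X'$ smooth and
projective, and let $B$ be very ample on $X'$. Choose a smooth projective $Z'$,
birational over $Z$, with a morphism $\pi':Z'\to X'$ lifting $\pi$. We omit pullbacks
from the notation. We first prove
\begin{equation}\label{flag}
\vol(A)\le\binom{n+k}{k}\,d\;\frac{\max(0,M\cdot B^{n-1})^{n}}{(B^{n})^{n-1}}.
\end{equation}

Choose general $B_{1},\dots,B_{n-1}\in|B|$, and put $Z_{0}=Z'$ and
$Z_{j}=\pi'^{-1}(B_{1}\cap\cdots\cap B_{j})$. By Bertini's theorem the $Z_{j}$ are smooth and
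irreducible. The curve $B_{1}\cap\cdots\cap B_{n-1}$ maps birationally to a curve $\Gamma\subset X$
meeting $U$, and $Z_{n-1}$ maps birationally to $Z_{\Gamma}$. Let $Z_{n}$ be a general fiber of
$Z_{n-1}$ over this curve. It is a smooth irreducible divisor in $Z_{n-1}$.

Let $m$ be sufficiently divisible and let $\sigma\ne 0$ be a section of $mA$ on $Z'$. Let
$\nu_{1}$ be its order along $Z_{1}$. Divide $\sigma$ by the $\nu_{1}$-th power of the equation of
$Z_{1}$ and restrict to $Z_{1}$. Let $\nu_{2}$ be the order of the result along $Z_{2}$, and
continue in this way. We obtain $\nu=(\nu_{1},\dots,\nu_{n})\in\mathbb{N}^{n}$ and a nonzero leading term
in $H^{0}(Z_{n},mN)$.

Filter $H^{0}(Z',mA)$ by the lexicographic order of $\nu$. Each graded piece embeds in
$H^{0}(Z_{n},mN)$. Since $N$ is nef, this space has dimension $dm^{k}/k!+O(m^{k-1})$.

If $\nu$ occurs, then
$$mA-(\nu_{1}+\cdots+\nu_{n-1})B-\nu_{n}Z_{n}$$
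is effective on $Z_{n-1}$. Its intersection with $N^{k}$ is thus nonnegative. Using the
hypothesis on $H$ and dividing by $d$, we get
$$(\nu_{1}+\cdots+\nu_{n-1})B^{n}+\nu_{n}\le m\,M\cdot B^{n-1}.$$
The number of $\nu\in\mathbb{N}^{n}$ satisfying this inequality is
$$\frac{m^{n}\max(0,M\cdot B^{n-1})^{n}}{n!\,(B^{n})^{n-1}}+O(m^{n-1}).$$
Multiplying the two estimates proves (\ref{flag}).

The right-hand side of (\ref{flag}) is unchanged when $B$ is rescaled. So
(\ref{flag}) holds for every ample $\mathbb{Q}$-divisor $B$. If $M$ is big, the proposition
now follows from Part 1 of Theorem \ref{quoted}, applied on a resolution of $X$.

If $M$ is not big, choose an ample $H_{0}$ on $X$, and let $a_{0}\ge 0$ be the infimum of the
numbers $a$ for which $M+aH_{0}$ is big. For rational $a>a_{0}$, the case just proved gives
$$\vol(A)\le\vol(A+a\pi^{*}H_{0})\le\binom{n+k}{k}d\,\vol(M+aH_{0}).$$
The right-hand side tends to $0$ as $a\to a_{0}$.
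\epfv

\begin{rema}
{\rm The flag in this proof is the one used to construct Okounkov bodies \cite{LM}.
The way in which $N^{k+1}$ bounds the orders of vanishing is a geometric version of
Zhang's inequality between height and essential minimum \cite{Zh}.}
\end{rema}

\section{Differential inequalities}

In this section we apply Proposition \ref{fibration} to the boundary of $\Mc_{g}$.
Throughout, $g\ge 4$. Then the general points of $\Mb_{g}$, of its divisor $\delta_{0}$, and of
$\Mb_{g-1}$ have no nontrivial automorphisms. In particular, $\delta_{0}$ is the class of a
prime $\mathbb{Q}$-Cartier divisor $\Delta_{0}\subset\Mc_{g}$. For $t\ge 0$, define
$$f_{g}(t)=\vol(\kappa-t\delta_{0}),\qquad v_{g}(t)=\frac{f_{g}(t)}{f_{g}(0)},\qquad
\varepsilon_{g}(t)=\frac{3(1+t)}{2g-4},$$
and define $f_{3}$ and $v_{3}$ in the same way.
The function $v_{g}$ is continuous and nonincreasing, with $v_{g}(0)=1$. It vanishes for
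large $t$, because $(\kappa-t\delta_{0})\cdot\kappa^{3g-4}$ is then negative.

Let $\xi:\Mc_{g-1,2}\to\Mc_{g}$ be the map identifying the two marked points. Its image is
$\Delta_{0}$.

\begin{lemma}\label{derivative}
The function $f_{g}$ is continuously differentiable on the set of $t>0$ with
$f_{g}(t)>0$. For rational $t$ in this set,
$$-f_{g}'(t)\le(3g-3)\vol\bigl(\xi^{*}(\kappa-t\delta_{0})\bigr).$$
\end{lemma}
\pf
Let $\mu:X\to\Mc_{g}$ be a resolution and let $S$ be the strict transform of $\Delta_{0}$. For
rational $t$ and divisible $m$, the spaces
$$H^{0}(X,m(\mu^{*}\kappa-tS))\quad\mbox{and}\quad H^{0}(\Mc_{g},m(\kappa-t\delta_{0}))$$
are equal. Indeed, both consist of the sections of $m\kappa$ vanishing to order at least
$mt$ along $\Delta_{0}$. So $f_{g}(t)=\vol(\mu^{*}\kappa-tS)$.

On this space, restriction to $S$ and pullback by $\xi$ have the same kernel, namely the
sections vanishing to order greater than $mt$. Hence
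$\vol_{X|S}(\mu^{*}\kappa-tS)\le\vol(\xi^{*}(\kappa-t\delta_{0}))$. Now apply Part 2 of Theorem
\ref{quoted}.
\epfv

\begin{lemma}\label{boundary}
For rational $t\ge 0$,
$$\vol\bigl(\xi^{*}(\kappa-t\delta_{0})\bigr)\le
36g^{4}(1+t)^{2}e^{9(1+t)/2}\,f_{g-1}\Bigl(\frac{t}{1+\varepsilon_{g}(t)}\Bigr).$$
\end{lemma}
\pf
Let $\pi:\Mc_{g-1,2}\to\Mc_{g-1}$ forget both points, and let $\delta_{0,\{1,2\}}$ be the divisor
where the two points lie on a rational tail. The standard pullback formulas
\cite[Chapter XVII]{ACG} give
\begin{align*}
\xi^{*}\kappa&=\pi^{*}\kappa+\psi_{1}+\psi_{2}-\delta_{0,\{1,2\}},\\
\xi^{*}\delta_{0}&=\pi^{*}\delta_{0}-\psi_{1}-\psi_{2}+E.
\end{align*}
Here $E$ is the sum of the boundary divisors whose node separates the two marked
points. Therefore
\begin{equation}\label{restrict}
\xi^{*}(\kappa-t\delta_{0})\le\pi^{*}(\kappa-t\delta_{0})+N,\qquad N=(1+t)(\psi_{1}+\psi_{2}).
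\end{equation}
The class $N$ is nef.

On $\Mb_{g-1}$ we have $\kappa_{0}=\chi$, where $\chi=2g-4$. For $a,b\ge 0$,
$$\pi_{*}(\psi_{1}^{a+1}\psi_{2}^{b+1})=\kappa_{a}\kappa_{b}+\kappa_{a+b},\qquad
\pi_{*}(\psi_{j}^{a+2})=\kappa_{a}.$$
It follows that
$$\pi_{*}(N^{2})=d:=2\chi(\chi+2)(1+t)^{2},\qquad
\pi_{*}(N^{3})=(6\chi+8)(1+t)^{3}\kappa.$$

Let $U\subset\Mc_{g-1}$ be the locus of smooth curves without nontrivial automorphisms.
The fiber of $\pi$ over $C\in U$ is $C\times C$. The forgetful map of stacks is flat. So
for a curve $\Gamma$ meeting $U$, the projection formula gives
$$N^{3}\cdot Z_{\Gamma}=(6\chi+8)(1+t)^{3}(\kappa\cdot\Gamma)
\le d\,\frac{3(1+t)}{\chi}\,(\kappa\cdot\Gamma).$$
Thus Proposition \ref{fibration} applies with $n=3g-6$, $k=2$ and $H=\varepsilon\kappa$, where
$\varepsilon=\varepsilon_{g}(t)$. Together with (\ref{restrict}), it gives
\begin{align*}
\vol\bigl(\xi^{*}(\kappa-t\delta_{0})\bigr)
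&\le\binom{3g-4}{2}d\,\vol\bigl((1+\varepsilon)\kappa-t\delta_{0}\bigr)\\
&=\binom{3g-4}{2}d\,(1+\varepsilon)^{3g-6}f_{g-1}\Bigl(\frac{t}{1+\varepsilon}\Bigr).
\end{align*}
Finally, $\binom{3g-4}{2}\le 9g^{2}/2$, $d\le 8g^{2}(1+t)^{2}$ and
$(1+\varepsilon)^{3g-6}\le e^{(3g-6)\varepsilon}=e^{9(1+t)/2}$.
\epfv

The Weil--Petersson volume of the moduli space of curves of genus $g$ with $n$
marked points is
$$V_{g,n}=\frac{(2\pi^{2})^{3g-3+n}}{(3g-3+n)!}\int_{\Mb_{g,n}}\kappa^{3g-3+n}.$$
Mirzakhani \cite[Theorem 1.2]{Mi} proved that for fixed $n\ge 0$ and $g\to\infty$,
$$\frac{V_{g,n+1}}{2gV_{g,n}}\to 4\pi^{2},\qquad\frac{V_{g,n}}{V_{g-1,n+2}}\to 1.$$
Hence $V_{g,0}/V_{g-1,0}\sim 64\pi^{4}g^{2}$. Since $\kappa$ is ample, $f_{g}(0)=\kappa^{3g-3}$, and so
\begin{equation}\label{ratio}
\frac{f_{g}(0)}{f_{g-1}(0)}\sim\frac{(3g)^{3}}{(2\pi^{2})^{3}}\,64\pi^{4}g^{2}
=\frac{216}{\pi^{2}}\,g^{5}.
\end{equation}

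\begin{thm}\label{system}
There is a constant $C_{0}>0$ such that, for all $g\ge 4$ and all $t>0$ with $v_{g}(t)>0$,
\begin{equation}\label{ode}
-v_{g}'(t)\le C_{0}(1+t)^{2}e^{9t/2}\,v_{g-1}\Bigl(\frac{t}{1+\varepsilon_{g}(t)}\Bigr).
\end{equation}
\end{thm}
\pf
For rational $t$, Lemmas \ref{derivative} and \ref{boundary} give
$$-f_{g}'(t)\le 108g^{5}(1+t)^{2}e^{9(1+t)/2}f_{g-1}\Bigl(\frac{t}{1+\varepsilon_{g}(t)}\Bigr).$$
By continuity the same holds for real $t$. Divide by $f_{g}(0)$. By (\ref{ratio}), the
quantity $g^{5}f_{g-1}(0)/f_{g}(0)$ is bounded.
\epfv

\section{The slope}

In this section we solve the system (\ref{ode}) and prove the main theorem. It is
convenient to set $v_{g}(t)=1$ for $t<0$. We first show that positivity passes from
genus $g$ to genus $g-1$.

\begin{lemma}\label{descent}
If $g\ge 4$, $t\ge 0$ and $v_{g}(t)>0$, then $v_{g-1}\bigl(t/(1+\varepsilon_{g}(t))\bigr)>0$.
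\end{lemma}
\pf
The function $v_{g}$ is continuous and eventually $0$. So there is $t'>t$ with
$v_{g}(t')>0$ and $v_{g}'(t')<0$. By (\ref{ode}), $v_{g-1}$ is positive at
$t'/(1+\varepsilon_{g}(t'))$. The function $t/(1+\varepsilon_{g}(t))$ is increasing and $v_{g-1}$ is
nonincreasing, so the result follows.
\epfv

\begin{thm}\label{big}
For all sufficiently large $G$, the class
$\kappa-\left(\frac{1}{5}\log G-1\right)\delta_{0}$ is big on $\Mc_{G}$.
\end{thm}
\pf
Put
$$T=\frac{\log G}{5},\qquad A=C_{0}(1+T)^{2}e^{9T/2},\qquad
\eta=\frac{3T(1+T)}{2G-4},\qquad w=\lceil 3AT\rceil.$$
Then $w\eta=O\bigl(G^{-1/10}(\log G)^{5}\bigr)$. We take $G$ so large that $w\eta\le 1$.

For $g\ge G$ and $0\le t\le T$, we have
$t/(1+\varepsilon_{g}(t))\ge t-t\varepsilon_{g}(t)\ge t-\eta$. So for $g\ge G$ and $t\le T$, Theorem
\ref{system} and Lemma \ref{descent} give
\begin{align}
&-v_{g}'(t)\le A\,v_{g-1}(t-\eta),\label{a}\\
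&v_{g}(t)>0\ \Longrightarrow\ v_{g-1}(t-\eta)>0.\label{b}
\end{align}
In (\ref{a}) we exclude two points, $t=0$ and the first zero of $v_{g}$. Away from these
points $v_{g}$ is continuously differentiable.

For $0\le j\le w$ and $0\le t\le T$, define
$$u_{j}(t)=v_{G+w-j}(t-j\eta),\qquad
\Phi(t)=2^{-w}+\sum_{j=0}^{w-1}2^{-j}u_{j}(t).$$
By (\ref{a}), $-u_{j}'\le Au_{j+1}$ for $j<w$. Since $u_{w}\le 1$, outside a finite set we have
$$-\Phi'\le A\sum_{j=0}^{w-1}2^{-j}u_{j+1}=2A\sum_{j=1}^{w}2^{-j}u_{j}\le 2A\Phi.$$
As $\Phi$ is continuous, $e^{2At}\Phi(t)$ is nondecreasing. Also $\Phi(0)\ge 1$, and
$w\log 2>2AT$. Thus
$$\Phi(T)\ge e^{-2AT}>2^{-w}.$$

It follows that $u_{j}(T)>0$ for some $j<w$, that is, $v_{G+w-j}(T-j\eta)>0$. Applying
(\ref{b}) $w-j$ times, we obtain $v_{G}(T-w\eta)>0$. Since $w\eta\le 1$, we conclude that
$v_{G}(T-1)>0$.
\epfv

We can now prove the main result.

\begin{thm}\label{main}
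For all sufficiently large $g$,
$$\frac{12\pi^{2}+o(1)}{(\log g)^{2}}\le s_{g}\le\frac{66}{\log g}.$$
In particular, $\lim_{g\to\infty}s_{g}=0$.
\end{thm}
\pf
The lower bound is Corollary \ref{lower}.

For the upper bound, let $T=\frac{1}{5}\log g$. By Theorem \ref{big} and the openness of
the big cone, there is a rational $T'\ge T$ for which
$$\kappa-(T'-1)\delta_{0}=12\lambda-T'\delta_{0}-\sum_{i\ge 1}\delta_{i}$$
is big. A nonzero section of a multiple of this class is a modular form $F$, of some
weight $k$, with
$$\frac{\ord_{0}F}{k}\ge\frac{T}{12}=\frac{\log g}{60}.$$
For large $g$ this is at least $1$, and Proposition \ref{compare} gives
$s_{g}\le 66/\log g$.
\epfv

We return to conformal field theory. Let $V$ be a holomorphic vertex operator
algebra of central charge $c$, so that $Z_{g}(V)$ is a modular form of weight $c/2$
(\cite{Co}, \cite{CC}). In its expansion along $\delta_{0}$, the coefficient of $q^{n}$ is
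obtained by contracting two-point functions of genus $g-1$ over dual bases of
$V_{(n)}$. This is the higher-genus form of the $q$-traces of \cite{H1}.

\begin{cor}\label{cft}
For all sufficiently large $g$, the following hold.
\begin{enumerate}
\item Two modular forms of genus $g$ and weight $c/2$ are equal if their expansions
along $\delta_{0}$ agree in all degrees $n\le c(\log g)^{2}/200$. In particular, this applies
to the partition functions of two holomorphic vertex operator algebras of central
charge $c$.

\item For infinitely many $c\in 24\mathbb{Z}_{+}$, there is a modular form of genus $g$ and
weight $c/2$, different from $Z_{g}\bigl((V^{\natural})^{\otimes c/24}\bigr)$, which agrees with it along
every boundary divisor in all degrees $n<c\log g/140$.
\end{enumerate}
\end{cor}
\pf
In Part 1, a nonzero difference would satisfy the hypothesis of Proposition
\ref{compare} with $\beta>(\log g)^{2}/100$. It would follow that
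$s_{g}\le 110/(\log g)^{2}$. Since $12\pi^{2}>118$, this contradicts Theorem \ref{main}.

For Part 2, Theorem \ref{main} gives a form $F\ne 0$, of some weight $k$, with
$\ord F\ge k\log g/70$. For $j\in\mathbb{Z}_{+}$, take $c=24jk$ and add $F^{12j}$ to the partition
function.
\epfv

\begin{rema}
{\rm Theorem \ref{main} also has a consequence for families of curves. Fix a large $g$, and
consider any complete one-parameter family of stable curves of genus $g$ passing through
a very general point of $\Mc_{g}$. It has nonnegative intersection with the effective
divisors constructed above, so $\deg\delta\le(66/\log g)\deg\lambda$. Thus
$\deg\kappa/\deg\lambda$ tends to $12$, uniformly over such nonconstant families.}
\end{rema}

\begin{rema}
{\rm Geometrically, the two halves of the proof describe the same picture. A wide collar
of a geodesic of length $\ell$ has modulus close to $\pi/\ell$. The bound in Theorem
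\ref{valence} then reads
$$\ord F\le\frac{c}{24}\Bigl(1+\frac{\ell^{2}}{4\pi^{2}}\Bigr),\qquad c=2k,$$
which is the familiar semiclassical relation between conformal weight and geodesic
length. Accordingly, $v_{g}(t)$ should be compared with the Weil--Petersson probability
that a surface has no nonseparating geodesic shorter than $2\pi\sqrt{t}$. By the Poisson
limit theorem of Mirzakhani--Petri \cite{MP}, this probability stays positive as $g\to\infty$.
The comparison suggested Theorem \ref{big}, but it is only a heuristic and is not used
in the proofs. It also suggests that $(\log g)^{-2}$ is the true order of $s_{g}$. We have
not proved this.}
\end{rema}

\begin{thebibliography}{BDPP}

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, {\it Geometry of
algebraic curves, Vol. II}, Springer, 2011.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, The
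pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira
dimension, {\it J. Algebraic Geom.} {\bf 22} (2013), 201--248.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, Differentiability of volumes
of divisors and a problem of Teissier, {\it J. Algebraic Geom.} {\bf 18} (2009), 279--308.

\bibitem[BS]{BS} P. Buser and P. Sarnak, On the period matrix of a Riemann surface of
large genus, {\it Invent. Math.} {\bf 117} (1994), 27--56.

\bibitem[CC]{CC} S. Carpi and G. Codogni, Vertex operator algebras, partition functions
and Teichm\"uller modular forms, arXiv:2605.26972.

\bibitem[Ch]{Ch} D. Chen, Covers of elliptic curves and the moduli space of stable
curves, {\it J. Reine Angew. Math.} {\bf 649} (2010), 167--205.

\bibitem[CFM]{CFM} D. Chen, G. Farkas and I. Morrison, Effective divisors on moduli
spaces of curves and abelian varieties, in: {\it A celebration of algebraic geometry},
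Clay Math. Proc. {\bf 18}, 2013, 131--169.

\bibitem[Co]{Co} G. Codogni, Vertex algebras and Teichm\"uller modular forms,
arXiv:1901.03079.

\bibitem[DGT]{DGT} C. Damiolini, A. Gibney and N. Tarasca, On factorization and vector
bundles of conformal blocks from vertex algebras, {\it Ann. Sci. \'Ec. Norm. Sup\'er.}
{\bf 57} (2024).

\bibitem[F]{F} G. Farkas, Koszul divisors on moduli spaces of curves, {\it Amer. J.
Math.} {\bf 131} (2009), 819--867.

\bibitem[FP]{FP} G. Farkas and M. Popa, Effective divisors on $\Mb_{g}$, curves on $K3$
surfaces, and the slope conjecture, {\it J. Algebraic Geom.} {\bf 14} (2005), 241--267.

\bibitem[Fay]{Fay} J. Fay, {\it Theta functions on Riemann surfaces}, Lecture Notes in
Math. {\bf 352}, Springer, 1973.

\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, {\it Vertex operator algebras
and the Monster}, Academic Press, 1988.

\bibitem[G]{G} B. Gui, Convergence of sewing conformal blocks, {\it Commun. Contemp.
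Math.} {\bf 26} (2024).

\bibitem[GZ]{GZ} B. Gui and H. Zhang, Analytic conformal blocks of $C_{2}$-cofinite vertex
operator algebras II: Convergence of sewing and higher genus pseudo-$q$-traces,
arXiv:2411.07707.

\bibitem[HM]{HM} J. Harris and I. Morrison, Slopes of effective divisors on the moduli
space of stable curves, {\it Invent. Math.} {\bf 99} (1990), 321--355.

\bibitem[Ho]{Ho} G. H\"ohn, {\it Selbstduale Vertexoperatorsuperalgebren und das
Babymonster}, Bonner Math. Schriften {\bf 286}, 1996.

\bibitem[H1]{H1} Y.-Z. Huang, Differential equations, duality and modular invariance,
{\it Commun. Contemp. Math.} {\bf 7} (2005), 649--706.

\bibitem[H2]{H2} Y.-Z. Huang, Modular invariance of (logarithmic) intertwining
operators, arXiv:2305.15152.

\bibitem[H3]{H3} Y.-Z. Huang, Some open problems in mathematical two-dimensional
conformal field theory, arXiv:1606.04493.

\bibitem[L]{L} R. Lazarsfeld, {\it Positivity in algebraic geometry I, II}, Springer, 2004.

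\bibitem[LM]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, Convex bodies associated to linear
series, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 783--835.

\bibitem[Mi]{Mi} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic
surfaces of large genus, {\it J. Differential Geom.} {\bf 94} (2013), 267--300.

\bibitem[MP]{MP} M. Mirzakhani and B. Petri, Lengths of closed geodesics on random
surfaces of large genus, {\it Comment. Math. Helv.} {\bf 94} (2019), 869--889.

\bibitem[Mo]{Mo} A. Moriwaki, Relative Bogomolov's inequality and the cone of positive
divisors on the moduli space of stable curves, {\it J. Amer. Math. Soc.} {\bf 11} (1998),
569--600.

\bibitem[P]{P} R. Pandharipande, Descendent bounds for effective divisors on $\Mb_{g}$,
{\it J. Algebraic Geom.} {\bf 21} (2012), 299--303.

\bibitem[PY]{PY} C. Poor and D. Yuen, Linear dependence among Siegel modular forms,
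{\it Math. Ann.} {\bf 318} (2000), 205--234.

\bibitem[R]{R} H. Rauch, A transcendental view of the space of algebraic Riemann
surfaces, {\it Bull. Amer. Math. Soc.} {\bf 71} (1965), 1--39.

\bibitem[S]{S} G. Segal, The definition of conformal field theory, in: {\it Topology,
geometry and quantum field theory}, Cambridge Univ. Press, 2004, 421--577.

\bibitem[T]{T} Y.-S. Tai, On the Kodaira dimension of the moduli space of abelian
varieties, {\it Invent. Math.} {\bf 68} (1982), 425--439.

\bibitem[Zh]{Zh} S. Zhang, Positive line bundles on arithmetic varieties, {\it J. Amer.
Math. Soc.} {\bf 8} (1995), 187--221.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras,
{\it J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}

\end{document}
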